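\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bu}{\mathbf{u}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{On the zeroth law of turbulence for the steady Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth force can sustain a three-dimensional flow whose velocity stays bounded, and whose rate of energy dissipation stays away from zero, as the viscosity vanishes. More precisely, we give one bounded domain with analytic stress-free boundary and one analytic, time-independent force for which the Navier-Stokes equations have smooth steady solutions with these two properties at every small viscosity. The dissipation takes place throughout the interior. The proof combines a majorization of Fourier coefficients along streamlines, an approximate reflection symmetry and a degree argument. A variant of the construction works in every domain, including the periodic box and domains with no-slip walls, for steady forces that converge in $C^\infty$. In the periodic box we also obtain a constant nonzero energy flux, and the four-thirds law, over an unbounded range of scales.
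\end{abstract}

\noindent\textbf{AMS subject classification.} 35B25, 35Q30, 76D05, 76F02.

\section{Introduction}\label{introduction}

This paper concerns the transfer of energy between scales in the three-dimensional Navier-Stokes equations. Le Jan and Sznitman \cite{lejan} encoded the interaction of Fourier modes in a stochastic cascade. Dascaliuc, Pham and Thomann \cite{dpt} used that cascade to obtain blowup and nonuniqueness for Montgomery-Smith's scalar model \cite{smith}. They left two matters open for the true equations: whether such conclusions survive the cancellations in the nonlinearity, and what the interaction of modes implies for the energy spectrum of turbulent flows. Nonuniqueness \cite{hwy,hqsz} and blowup with a smooth force \cite{openai,leiren} have since been established by other methods. We take up the basic question behind the second matter. Can the true nonlinearity carry energy from a smooth force down to the viscous scale, at a rate that does not vanish with the viscosity?

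We answer this question affirmatively, by a deterministic construction. There are two obstacles. First, a flow with this property has gradients of size at least $\nu^{-1/2}$, where $\nu$ is the viscosity, and a smooth force cannot act at the corresponding scale. The fine structure has to maintain itself. Second, the flows we build contain about $\nu^{-1/2}$ oscillations, so a small loss of amplitude from one oscillation to the next would destroy them. We let the oscillations feed on a short-wave instability of the mean flow, and we control their amplitude by a reflection symmetry. The precise setting is the following.

Consider the steady incompressible Navier-Stokes equations in a domain $\Omega$ of dimension three:
\begin{equation}\label{NS}\tag{NS}
\bu\cdot\nabla\bu+\nabla p=\nu\Delta\bu+f,\qquad \operatorname{div}\bu=0 .
\end{equation}
Let $\DD\bu$ denote the symmetric part of $\nabla\bu$ and $\mathbf n$ the unit normal. The stress-free condition is
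\begin{equation}\label{SF}\tag{SF}
\bu\cdot\mathbf n=0,\qquad (\DD\bu\,\mathbf n)\times\mathbf n=0\qquad\text{on }\partial\Omega .
\end{equation}
Under \eqref{SF}, as under no-slip or periodic conditions, the boundary does no work, and the rate of dissipation is $2\nu\int|\DD\bu|^2=\int f\cdot\bu$. A family of solutions exhibits the \emph{dissipation anomaly} if
\begin{equation}\label{anomaly}
\limsup_{\nu\to0}\int_\Omega|\bu_\nu|^2<\infty
\qquad\text{and}\qquad
\liminf_{\nu\to0}\ \nu\int_\Omega|\DD\bu_\nu|^2>0 .
\end{equation}
For time-dependent solutions one takes long-time averages in \eqref{anomaly}. The assertion that \eqref{anomaly} holds for flows forced at large scales is known as the zeroth law of turbulence, and it is a basic hypothesis of Kolmogorov's theory (see \cite{frisch}).

Doering and Foias \cite{df} proved the corresponding upper bound on the dissipation in the periodic box, and Doering, Eckhardt and Schumacher \cite{des} proved one between stress-free walls. In two dimensions a smooth force cannot produce the anomaly \cite{ad}. In three dimensions, Bru\`e and De Lellis \cite{bdl} constructed forced solutions with anomalous dissipation on a finite time interval. Their result was extended to Onsager-critical classes in \cite{bccds}, to long-time averages by Cheskidov \cite{cheskidov}, and to time-independent forces by Johansson and Sorella \cite{js}. In these examples the force itself builds the small scales, and it is controlled uniformly in $\nu$ only in spaces with less than one derivative. The anomaly also occurs in boundary layers with suction \cite{dsw}, where fluid crosses the wall. To our knowledge, no example of \eqref{anomaly} has been known for a fixed smooth force in a closed container, or for forces bounded in $C^\infty$ in the periodic box.

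Our first and main goal is to prove \eqref{anomaly} for a single force (Theorem \ref{main}). The domain is a toroidal shell with analytic boundary, the boundary condition is \eqref{SF}, and the force is analytic and divergence-free. None of them depends on $\nu$. For every small $\nu$ we find a smooth steady solution, bounded uniformly in $\nu$, whose dissipation has a positive lower limit in every open subset of the shell. The instability behind it is of the kind described by Bayly \cite{bayly} and by Lifschitz and Hameiri \cite{lh}. Nonlinear short waves that feed on a mean flow appear in the asymptotic theory of Hall and Lakin \cite{hl}. For our purposes the waves must have an amplitude independent of $\nu$, and the equations must be solved exactly. We use the stream function as a coordinate, following von Mises, and regard it as a time variable in which the equations are nearly reversible, following Kirchg\"assner \cite{kirch}. The key step is a quantitative form of this reversibility (Proposition \ref{reflection}). It keeps the amplitude almost constant across the whole shell. We can then count oscillations along a homotopy, as in Rabinowitz's work on nonlinear eigenvalue problems \cite{rab}.

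Our second goal is to remove the restriction on the geometry (Theorem \ref{anydomain}). We construct compactly supported steady solutions satisfying \eqref{anomaly}, with steady forces that converge in $C^\infty$ as $\nu\to0$. They can be placed in the periodic box, in the whole space, or in any domain with no-slip walls. In particular, the scaling of the Doering-Foias bound is attained by uniformly smooth forces.

Our third goal is to read these solutions on the Fourier side (Corollary \ref{flux}). The energy flux produced by the vector product that drives the cascade in \cite{lejan,dpt} is asymptotically a positive constant for all wavenumbers $1\ll\kappa\ll\nu^{-1/2}$. Thus the cancellations in that product do not prevent a sustained transfer of energy to arbitrarily small scales.

The paper is arranged in three further sections. Section \ref{setup} introduces the domain, the force and the instability. Section \ref{reduction} reduces the equations to one scalar amplitude and proves the reflection estimate. Section \ref{applications} contains the three results above, together with remarks on what they leave open. A lemma on a periodic cell problem is proved in the appendix.

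\section{Toroidal setup and short-wave instability}\label{setup}

This section fixes the geometry and the force, and identifies the mode that will carry the oscillations. We use two small parameters. The first, $\epsilon$, is the strength of the force and is fixed in Lemma \ref{floquet}. The second, $\delta$, is both the thickness of the shell and the reciprocal of its major radius.

\subsection{The domain and the force}

By the Cauchy-Kovalevskaya theorem, there is $n_0>0$ such that the problem
\begin{equation}\label{CK}
\partial_nX=\frac{(-\partial_xX_2,\ \partial_xX_1)}{(1+\delta X_1)\,|\partial_xX|^2},
\qquad X|_{n=0}=(\sin x,\cos x)
\end{equation}
has a solution $X=(X_1,X_2)$ that is analytic in $(x,n,\delta)$ for $x\in\R/2\pi\mathbb Z$ and $|n|,|\delta|<n_0$. After decreasing $n_0$, the map $(x,n)\mapsto X$ is an embedding. For $0<\delta<n_0/2$ we define coordinates $(x,n,y)$ in terms of the cylindrical coordinates $(r,\theta,z)$ of $\R^3$ by
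\[
r=\delta^{-1}+X_1(x,n),\qquad z=X_2(x,n),\qquad \theta=\delta y .
\]
By \eqref{CK} they are orthogonal and preserve volume. The Euclidean metric is
\[
g_1^2\,dx^2+g_2^2\,dn^2+g_3^2\,dy^2,\qquad
g_1=|\partial_xX|,\quad g_2=|\partial_nX|,\quad g_3=1+\delta X_1,\quad g_1g_2g_3=1 .
\]
We write $\partial_x,\partial_n,\partial_y$ also for the coordinate vector fields. The domain and the force are
\begin{equation}\label{force}
\Omega=\{0<n<\delta\},\qquad
f=\frac{\epsilon^2}{2}\,\partial_x+\frac{\epsilon\sin x}{g_3^2}\,\partial_y .
\end{equation}
The force is analytic, divergence-free and tangent to $\partial\Omega$. It exerts no net torque about the axis, since $f\cdot\partial_y=\epsilon\sin x$.

It is useful to have one more parameter $\tau\in[1/2,2]$. Put $\mu=\nu\sqrt\tau$. If $\bu$ solves the equations with viscosity $\mu$ and force $\tau f$, then $\bu/\sqrt\tau$ solves \eqref{NS} with viscosity $\nu$ and force $f$. We look for $\bu$ in the form
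\begin{equation}\label{velocity}
\bu=u\,\partial_x+v\,\partial_n+\Big(w+\frac{\epsilon}{2\delta}\Big)\partial_y .
\end{equation}
The constant term is a rigid rotation with angular velocity $\epsilon/2$. We absorb its centrifugal force in the pressure. The equations with viscosity $\mu$ and force $\tau f$ then read
\begin{equation}\label{components}
\begin{aligned}
Du+g_1^{-2}p_x&=\mu\Delta_0u+\mu R_1+Q_1+\tau\epsilon^2/2,\\
Dv+g_2^{-2}p_n&=\mu\Delta_0v+\mu R_2+Q_2,\\
Dw+g_3^{-2}p_y&=\mu\Delta_0w+\mu R_3+Q_3+\tau\epsilon g_3^{-2}\sin x,\\
u_x+v_n+w_y&=0,
\end{aligned}
\end{equation}
where
\[
D=u\partial_x+v\partial_n+\Big(w+\frac\epsilon{2\delta}\Big)\partial_y,\qquad
\Delta_0=g_1^{-2}\partial_x^2+g_2^{-2}\partial_n^2+g_3^{-2}\partial_y^2 .
\]
The $R_i$ are the lower-order terms of the vector Laplacian, so they are linear in $(u,v,w)$ and its first derivatives. The $Q_i$ are polynomials of degree two in $(u,v,w)$. They collect the Christoffel terms and the Coriolis force $-\epsilon e_z\times(u\partial_x+v\partial_n+w\partial_y)$. The coefficients of $R_i$ and $Q_i$ are analytic in $(x,n,\delta)$, including at $\delta=0$. Beyond this, we need only that
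\begin{equation}\label{flat}
g_1=g_2=g_3=1,\quad Q_1=\epsilon w\cos x,\quad Q_3=-\epsilon u\cos x
\qquad\text{when }\delta=n=v=0 .
\end{equation}
Indeed, the metric is constant along $n=0$ when $\delta=0$. Only the Coriolis force then contributes to $Q_1$ and $Q_3$, and $\partial_xX_1=\cos x$.

Since $2\DD\bu(\partial_x,\partial_n)=g_1^2u_n+g_2^2v_x$ and $2\DD\bu(\partial_y,\partial_n)=g_3^2w_n+g_2^2v_y$, condition \eqref{SF} becomes
\begin{equation}\label{bc}
v=u_n=w_n=0\qquad\text{at }n=0,\delta .
\end{equation}

\subsection{The unstable mode}

At $\delta=n=\mu=0$, the first and third equations in \eqref{components} are solved by $u=1$, $v=0$, $w=w_\tau(x)$ and $p=p_\tau(x)$, where
\begin{equation}\label{base}
w_\tau=-\epsilon(\sin x+\tau\cos x),\qquad p_\tau'=\epsilon w_\tau\cos x+\tau\epsilon^2/2 .
\end{equation}
The function $p_\tau'$ has mean zero, so $p_\tau$ is periodic. A perturbation $Y$ of $(u,w)$ that oscillates rapidly in $n$ does not change the pressure to leading order. It therefore obeys $Y_x=MY$, with
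\[
M=\epsilon\begin{pmatrix}0&\cos x\\-\tau\sin x&0\end{pmatrix}.
\]

\begin{lem}\label{floquet}
If $\epsilon>0$ is small enough, there are a number $\lambda=\lambda(\tau)\in(0,1)$ and a real, invertible, $2\pi$-periodic matrix $E(x)$, both analytic in $(x,\tau)$ for $\tau\in[1/2,2]$, such that
\begin{equation}\label{Eeq}
E'=ME-E\Lambda,\qquad \Lambda=\operatorname{diag}(\lambda,-\lambda).
\end{equation}
Moreover, $\lambda$ and $\lambda/\sqrt\tau$ have positive derivatives in $\tau$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the monodromy matrix of $Y_x=MY$. It has determinant one. Since $M$ has mean zero, Picard's iteration gives
\[
\mathcal M=I+\int_0^{2\pi}\!\!\int_0^xM(x)M(x')\,dx'dx+O(\epsilon^3)
=I+\epsilon^2\operatorname{diag}(\pi\tau,-\pi\tau)+O(\epsilon^3).
\]
Thus $\epsilon^{-2}(\mathcal M-I)$ is analytic in $(\epsilon,\tau)$ and has simple real eigenvalues for small $\epsilon$. The eigenvalues of $\mathcal M$ are $e^{\pm2\pi\lambda}$, with $\lambda=\epsilon^2(\tau/2+O(\epsilon))$ in $C^1[1/2,2]$. The two corresponding solutions, multiplied by $e^{\mp\lambda x}$, are the columns of $E$.
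\end{proof}

We fix a rational $\epsilon$ with this property and denote the first column of $E$ by $E_1$. Viscosity balances the growth of this mode at the wavenumber
\begin{equation}\label{kdef}
k=k(\tau)=\sqrt{\lambda/\mu}.
\end{equation}
Note that $\sqrt\nu\,k(\tau)$ is independent of $\nu$ and has a positive derivative.

\section{Majorizing estimates and reflection symmetry}\label{reduction}

We now restrict to axisymmetric flows and reduce \eqref{components} to an equation for the amplitude of the unstable mode. Let $a>0$ denote the intended size of that amplitude. Throughout the section we assume
\begin{equation}\label{order}
\sqrt\nu\le\delta\le a^2,\qquad a\le a_0,
\end{equation}
where $a_0$ is a small constant. The constants $c$, $C$, and those implied by $O(\cdot)$, are independent of $\nu,\delta,a,\tau$.

\subsection{The equations along streamlines}

We describe the streamlines as graphs $n=h(x,\psi)$, $0\le\psi\le\delta$. For a function $F(x,\psi)$, let $\langle F\rangle$ be its mean in $x$ and $\bar F$ its mean in $\psi$, and put $F^\sharp=\bar F-\langle\bar F\rangle$. The new unknowns are three small functions $\alpha,\beta,\gamma$ of $(x,\psi)$. We set
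\begin{equation}\label{mises}
q=\frac1{1-\langle\bar\alpha\rangle},\quad
h=q\int_0^\psi(1-\alpha)\,d\psi',\quad
u=\frac1{1-\alpha},\quad v=q\beta u,\quad w=w_\tau+\gamma .
\end{equation}
Suppose for the moment that
\begin{equation}\label{constraint}
\alpha_x+\beta_\psi=0,\qquad \beta=0\ \text{ at }\psi=0,\delta .
\end{equation}
Then $\bar\alpha$ is constant, $h(x,\delta)=\delta$ and $h_x=q\beta$. Hence $(x,\psi)\mapsto(x,h)$ is a change of variables onto the cross-section of $\Omega$. The function $q\psi$ is a stream function for $(u,v)$, so $u_x+v_n=0$. The operators in \eqref{components} transform by the rules
\begin{equation}\label{rules}
n\to h,\qquad \partial_n\to q^{-1}u\,\partial_\psi,\qquad
\partial_x\to\partial_x-\beta u\,\partial_\psi,\qquad D\to u\,\partial_x .
\end{equation}

For arbitrary small $\alpha,\beta,\gamma$, we use \eqref{mises} and \eqref{rules} to \emph{define}
\begin{align*}
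P_1&=g_1^2\big(-Du+\mu\Delta_0u+\mu R_1+Q_1+\tau\epsilon^2/2\big),\\
P_2&=g_2^2\big(-Dv+\mu\Delta_0v+\mu R_2+Q_2\big),\\
P_3&=-Dw+\mu\Delta_0w+\mu R_3+Q_3+\tau\epsilon g_3^{-2}\sin x .
\end{align*}
Under \eqref{constraint}, the system \eqref{components} says that $P_3=0$ and that $(P_1+q\beta P_2,\ q(1-\alpha)P_2)$ is a gradient in the variables $(x,\psi)$. With $L=\partial_x-\mu(\partial_x^2+\partial_\psi^2)$, we define remainders $N_i$ by
\begin{equation}\label{Ndef}
\begin{aligned}
P_1+q\beta P_2&=p_\tau'-L\alpha+\epsilon\gamma\cos x+N_1,\\
q(1-\alpha)P_2&=-L\beta+N_2,\\
P_3&=-L\gamma-\tau\epsilon\alpha\sin x+N_3 .
\end{aligned}
\end{equation}
Only the structure of these remainders matters. Let $\mathbf s=(\delta,h,q-1,\alpha,\beta,\gamma)$. By the chain rule, each $N_i$ is a finite sum of terms $\Theta(x,\tau,\mathbf s)\,T$, where $\Theta$ is analytic near $\mathbf s=0$ and
\begin{equation}\label{types}
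T\in\{1,\ \ \partial_x\phi,\ \ \mu,\ \ \mu\,\partial\phi,\ \ \mu\,\partial^2\phi,\ \ \mu\,\partial\phi\,\partial\tilde\phi\},
\qquad \phi,\tilde\phi\in\{\alpha,\beta,\gamma\}.
\end{equation}
Each $\partial$ stands for $\partial_x$ or $\partial_\psi$. After like terms are collected, the following hold.
\begin{enumerate}
\item[(S1)] If $T=\partial_x\phi$ or $T=\mu\partial^2\phi$, then $\Theta=0$ at $\mathbf s=0$.
\item[(S2)] In $N_1$ and $N_3$, the coefficient of $T=1$ vanishes at $\mathbf s=0$, together with its first derivatives in $q,\alpha,\gamma$.
\end{enumerate}
Property (S1) holds because at $\mathbf s=0$ the transport terms and the second-order terms on the left of \eqref{Ndef} are exactly $-L\alpha$, $-L\beta$, $-L\gamma$. For (S2), set $\delta=h=\beta=0$ and use \eqref{flat} and \eqref{base}. The coefficient of $T=1$ is then $0$ in $N_1$, and it is $\tau\epsilon(1+\alpha-u)\sin x=O(\alpha^2)$ in $N_3$.

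We extend $\alpha,\gamma,N_1,N_3$ to even, and $\beta,N_2$ to odd, $2\delta$-periodic functions of $\psi\in\R$. Let $\PP$ be the Leray projection on the resulting flat two-dimensional torus, and put
\[
F=(\epsilon\gamma\cos x+N_1,\ N_2).
\]

\begin{prop}\label{back}
Let $\alpha,\beta,\gamma\in W^{2,\infty}$ have the above parities and be small in $L^\infty$. Suppose that, for some constant $\varkappa$,
\begin{equation}\label{system}
L(\alpha,\beta)=\PP F,\qquad L\gamma+\tau\epsilon\alpha\sin x=N_3+\varkappa .
\end{equation}
Then \eqref{velocity} and \eqref{mises} define a field $\bu\in C^\infty(\overline\Omega)$, and $\bu/\sqrt\tau$ solves \eqref{NS} and \eqref{SF}.
\end{prop}

\begin{proof}
The periodic function $\alpha_x+\beta_\psi$ has mean zero and is annihilated by $L$, so it vanishes. By parity, $\beta=\alpha_\psi=\gamma_\psi=0$ at $\psi=0,\delta$. This gives \eqref{constraint} and \eqref{bc}, and $\bu\in W^{2,\infty}(\Omega)$.

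Since $F-\PP F$ is the gradient of a periodic function, \eqref{Ndef} shows that the first two equations in \eqref{components} hold with a single-valued pressure. Also $P_3=-\varkappa$. Thus $\bu$ solves the equations with viscosity $\mu$ and force $\tau f+\varkappa\partial_y$. We multiply them by the rigid rotation $\partial_y$, which is tangent to $\partial\Omega$, and integrate. By \eqref{SF}, the convective, pressure and viscous terms give zero. So does $f$. Hence $\varkappa=0$. Smoothness follows from elliptic regularity for the Stokes system with the condition \eqref{SF}.
\end{proof}

\subsection{Reduction to a scalar amplitude}

We majorize Fourier coefficients in $x$ only. For $G=\sum_mG_m(\psi)e^{imx}$, let
\[
\|G\|_s=\sum_{m\in\mathbb Z}(1+|m|)^s\|G_m\|_{L^\infty},\qquad
\tn{G}_s=\|G\|_{s+1}+\sqrt\nu\,\|G_\psi\|_s+\nu\|\nabla^2G\|_s ,
\]
where $\nabla=(\partial_x,\partial_\psi)$. For $s\ge0$, $\|\cdot\|_s$ is a Banach algebra norm. Given $\psi_0\in\R$, we denote by $\|\cdot\|_*$ and $\tn{\cdot}_*$ the norms $\|\cdot\|_0$ and $\tn{\cdot}_0$ with the weight $e^{-\eta|\psi-\psi_0|/\sqrt\nu}$ inserted in every $L^\infty$ norm. Here $\eta>0$ is a small constant. Clearly $\|GH\|_*\le\|G\|_0\|H\|_*$.

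For a pair $V=(V_1,V_2)$, put $\Pi V=(\langle V_1\rangle,0)$ and $\cL=L-\Lambda+2\lambda\Pi$.

\begin{lem}\label{linear}
The following hold for periodic functions if $\eta$ and $a_0$ are small.
\begin{enumerate}[(a)]
\item For $s=0,1$ we have $\tn{\cL^{-1}G}_s\le C\|G\|_s$ and $\tn{\cL^{-1}G}_*\le C\|G\|_*$. On functions with $\langle G\rangle=0$ we have $\tn{L^{-1}G}_s\le C\|G\|_s$.
\item If $G_1$ is even and $G_2$ is odd in $\psi$, then $\PP G$ has the same parities, $\langle(\PP G)_2\rangle=0$, and
\[
\|\PP G\|_s\le C\|G\|_s,\qquad \|\PP G-(G_1-G_1^\sharp,0)\|_s\le C\delta\|G\|_{s+1}.
\]
\item There is a linear operator $S$ on pairs of functions of $x$, with $\|S\bar G\|_1\le C\|\bar G\|_1$, that has the following property. If $\bar Y=(\bar\alpha,\bar\gamma)$ depends only on $x$ and $(L-M)\bar Y=\bar G+S\bar G$, then $S\bar G=(-(\epsilon\bar\gamma\cos x)^\sharp,\varkappa)$ for a constant $\varkappa$.
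\end{enumerate}
\end{lem}

\begin{proof}
For Part (a), note that on each component of each Fourier mode the operator is $\omega-\mu\partial_\psi^2$. For $\cL$ we have $\omega=im+\mu m^2\mp\lambda$ if $m\ne0$, and $\omega=\lambda$ if $m=0$. For $L$ we have $\omega=im+\mu m^2$ with $m\neq0$. In all cases $|\arg\omega|\le3\pi/4$ and $|\omega|\ge c(1+|m|+\mu m^2)$. The inverse is convolution on $\R$ with $(4\mu\omega)^{-1/2}\exp(-\sqrt{\omega/\mu}\,|\psi|)$. So the solution $W_m$ satisfies
\[
|\omega|\,\|W_m\|_{L^\infty}+\sqrt{\mu|\omega|}\,\|W_m'\|_{L^\infty}+\mu\|W_m''\|_{L^\infty}\le C\|G_m\|_{L^\infty}.
\]
The same bound holds with the weight once $2\eta/\sqrt\nu\le\operatorname{Re}\sqrt{\omega/\mu}$ for all $m$. Summing over $m$ gives (a).

For Part (b), write $\PP G=G-\nabla\pi$. On the mode $m=0$ we have $\PP G=(G_1,0)$. For $m\ne0$,
\[
\pi_m=-\frac{e^{-|m||\cdot|}}{2|m|}*\big(imG_{1,m}+G_{2,m}'\big).
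\]
Thus $(\nabla\pi)_m$ is obtained from $G_m$ by convolution with measures of mass at most $2$. This proves the first bound. The two components of $\PP G-(G_1-G_1^\sharp,0)$ have mean zero in $\psi$. Their $\psi$-derivatives are $-\partial_x\pi_\psi$ and $-\partial_x(\PP G)_1$. Integrating in $\psi$ gives the second bound.

For Part (c), consider the following problem for functions $\bar\alpha,\bar\gamma$ of $x$ and a constant $\varkappa$:
\begin{equation}\label{mean}
L\bar\alpha=\langle\epsilon\bar\gamma\cos x\rangle+\bar G_1,\qquad
L\bar\gamma=-\tau\epsilon\bar\alpha\sin x+\varkappa+\bar G_2,\qquad \langle\bar\gamma\rangle=0 .
\end{equation}
The nonzero modes of the first equation determine $\bar\alpha-\langle\bar\alpha\rangle$. The other two equations then determine $\varkappa$ and $\bar\gamma$ in terms of $\langle\bar\alpha\rangle$. What remains is the mean of the first equation. It is a linear equation for $\langle\bar\alpha\rangle$ with coefficient
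\[
-\tau\epsilon^2\langle\cos x\,L^{-1}\sin x\rangle=\frac{\tau\epsilon^2}{2(1+\mu^2)}\ge c .
\]
So \eqref{mean} has a unique solution, bounded by $C\|\bar G\|_1$. Using it, we define $S\bar G=(-(\epsilon\bar\gamma\cos x)^\sharp,\varkappa)$. Then \eqref{mean} gives $(L-M)(\bar\alpha,\bar\gamma)=\bar G+S\bar G$. It remains to see that $L-M$ is injective on functions of $x$. By \eqref{Eeq},
\begin{equation}\label{conj}
(L-M)(EV)=E(L-\Lambda)V-2\mu E'V_x-\mu E''V .
\end{equation}
On functions of $x$ the symbols of $L-\Lambda$ have modulus at least $c(1+|m|)$. This proves injectivity for small $\mu$.
\end{proof}

From now on we write $Y=(\alpha,\gamma)=EV$. Define
\begin{gather*}
G=\big((\PP F)_1-\epsilon\gamma\cos x+(\epsilon\gamma\cos x)^\sharp,\ N_3\big),\\
\cG=E^{-1}\big(G+S\bar G+2\mu E'V_x+\mu E''V\big),\qquad \cH=(\PP F)_2 .
\end{gather*}
For $0\le\sigma\le1$ we consider the system
\begin{equation}\label{homotopy}
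(L-\Lambda)V=\sigma\cG(V,\beta),\qquad L\beta=\sigma\cH(V,\beta),
\end{equation}
where $V$ is even, $\beta$ is odd and $\langle\beta\rangle=0$. When $\sigma=1$, identity \eqref{conj} gives $(L-M)Y=G+S\bar G$. Averaging in $\psi$ and applying Lemma \ref{linear} (c), we find $S\bar G=(-(\epsilon\gamma\cos x)^\sharp,\varkappa)$. Hence \emph{a solution of \eqref{homotopy} with $\sigma=1$ solves \eqref{system}.} For $\sigma<1$ we neither have nor use \eqref{constraint}.

\begin{lem}\label{nonlinear}
Fix $K\ge1$, and let $a_0$ be small depending on $K$. Then $\|\cG(0,0)\|_1+\|\cH(0,0)\|_1\le Ca^2$. On the ball $\tn V_1+\tn\beta_1\le Ka$,
\begin{align*}
\|\cG(V,\beta)-\cG(\tilde V,\tilde\beta)\|_1&\le Ca\,\tn{V-\tilde V}_1+C\,\tn{\beta-\tilde\beta}_1,\\
\|\cH(V,\beta)-\cH(\tilde V,\tilde\beta)\|_1&\le Ca\,\tn{V-\tilde V}_1+Ca\,\tn{\beta-\tilde\beta}_1 ,
\end{align*}
where $C$ may depend on $K$.
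\end{lem}

\begin{proof}
On the ball we have $\|\mathbf s\|_2\le Ca$, and $h$ has size and Lipschitz constant $O(\delta)$ in $\|\cdot\|_2$. Expanding in powers of $\mathbf s$, we see that each coefficient $\Theta$ acts as an analytic map in this Banach algebra.

Write $N_i=N_i'+N_i''$, where $N_i'$ is the term with $T=1$. Every $\phi\in\{\alpha,\beta,\gamma\}$ satisfies
\[
\|\phi_x\|_1+\sqrt\mu\,\|\partial\phi\|_1+\mu\|\partial^2\phi\|_1\le C\tn\phi_1 .
\]
By (S1) and \eqref{order}, $N_i''$ is therefore $O(\nu)$ at the origin and has Lipschitz constant $O(a)$ in $\|\cdot\|_1$. By (S2), $N_1'$ and $N_3'$ are $O(\delta)$ at the origin. They have Lipschitz constant $O(a)$ in $V$ and $O(1)$ in $\beta$.

The field $F'=(\epsilon\gamma\cos x+N_1',N_2')$ contains no derivatives. So it has size and Lipschitz constant $O(1)$ in the stronger norm $\|\cdot\|_2$. Lemma \ref{linear} (b), applied to $F'$, yields
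\[
(G_1,\cH)=\big(N_1'-(N_1')^\sharp,\,0\big)+\PP(N_1'',N_2'')+\mathcal R,
\]
where $\mathcal R$ has size and Lipschitz constant $O(\delta)$ in $\|\cdot\|_1$. The lemma follows, since $S$ is bounded.
\end{proof}

The operator $L-\Lambda$ differs from $\cL$ only on the scalar function
\[
A(\psi)=\langle V_1\rangle,
\]
on which it acts as $-\mu(\partial_\psi^2+k^2)$. We call $A$ the \emph{amplitude}. All other components are determined by it.

\begin{prop}\label{slaving}
There is $K$ with the following property. Let $B\in C([0,\delta])$ satisfy $|B|\le2a$, and extend it to an even $2\delta$-periodic function. Then the system
\begin{equation}\label{aux}
\cL V=2\lambda(B,0)+\sigma\cG(V,\beta),\qquad L\beta=\sigma\cH(V,\beta)
\end{equation}
has a unique solution with $\tn V_1+a^{-1/2}\tn\beta_1\le Ka$. It depends continuously on $(B,\tau,\sigma)$ and satisfies
\begin{equation}\label{small}
\tn{V-(A,0)}_1+\tn\beta_1+\|\cG\|_1\le Ca^2,\qquad \tn{\beta_\psi}_0\le C .
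\end{equation}
It solves \eqref{homotopy} if and only if $A=B$.
\end{prop}

\begin{proof}
By Lemma \ref{linear} (a), we can choose $K$ so that $\tn{\cL^{-1}(2\lambda B,0)}_1\le Ka/2$. We invert $\cL$ and $L$ in \eqref{aux} and use the norm $\tn V_1+a^{-1/2}\tn\beta_1$. By Lemma \ref{nonlinear}, the terms containing $\sigma$ have Lipschitz constant $O(a^{1/2})$ and are $O(a^{3/2})$ at the origin. The contraction mapping theorem gives existence, uniqueness and continuity.

Lemma \ref{nonlinear} now gives $\|\cH\|_1\le Ca^2$. Hence $\tn\beta_1\le Ca^2$, and then $\|\cG\|_1\le Ca^2$. Applying $I-\Pi$ to the first equation gives the bound on $V-(A,0)$. Finally, $L\beta_\psi=-\sigma\partial_x(\PP F)_1$, and the right side is bounded in $\|\cdot\|_0$. This gives the bound on $\beta_\psi$.
\end{proof}

\subsection{Reflection symmetry}

By \eqref{small}, the amplitude of a solution satisfies $k^{-2}A''+A=O(a^2)$. This controls a few oscillations, but the interval $[0,\delta]$ contains about $\delta/\sqrt\nu$ of them. The next estimate shows that the errors of size $a^2$ do not accumulate.

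\begin{prop}[Reflection principle]\label{reflection}
Let $(V,\beta)$ be a solution given by Proposition \ref{slaving} with $A=B$. If $A'(\psi_0)=0$, then for $|t|\le4/k$,
\[
|A(\psi_0+t)-A(\psi_0-t)|+k^{-1}|A'(\psi_0+t)+A'(\psi_0-t)|\le C\sqrt\nu .
\]
\end{prop}

\begin{proof}
We split $\cG$ into a reversible part, a slowly varying part and an error. Write $\PP F=F-\nabla\pi$. Then $G=(N_1-\pi_x+(\epsilon\gamma\cos x)^\sharp,N_3)$. The slowly varying part is
\[
\cG^{\rm sl}=E^{-1}\big[(-\pi_x+(\epsilon\gamma\cos x)^\sharp,\,0)+S\bar G\big].
\]
Here only $\pi_x$ depends on $\psi$. Hence
\[
\|\partial_\psi\cG^{\rm sl}\|_0\le C\|\pi_\psi\|_1\le C\|F\|_1\le C .
\]

Let $\Phi$ be the sum of those terms of $E^{-1}(N_1,N_3)$ in which $T$ is $1$, $\partial_x\phi$, a component of $\mu Y_{\psi\psi}$, or $\mu$ times a product of two components of $Y_\psi$. Every other $T$ in \eqref{types} is $O(\sqrt\nu)$ in $\|\cdot\|_0$. Indeed, the bounds on $\tn V_1$, $\tn\beta_1$ and $\tn{\beta_\psi}_0$ show that
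\[
\phi_x,\quad\phi_{xx},\quad\beta_\psi,\quad\beta_{x\psi},\quad
\sqrt\nu\,Y_\psi,\quad\sqrt\nu\,Y_{x\psi},\quad\sqrt\nu\,\beta_{\psi\psi}
\]
are all bounded in that norm. Therefore
\[
\cG=\Phi+\cG^{\rm sl}+\cG^{\rm er},\qquad \|\cG^{\rm er}\|_0\le C\sqrt\nu .
\]

On $0<\psi<\delta$ we have
\[
\Phi=\Phi\big(x,\ V,\ V_x,\ \sqrt\mu\,V_\psi,\ \mu V_{\psi\psi};\ \mathbf b\big),\qquad \mathbf b=(h,\beta,\beta_x),
\]
for an analytic function $\Phi$ that is even in the argument $\sqrt\mu\,V_\psi$. The numbers $q,\tau,\delta$ enter as parameters. By evenness, the formula holds for all $\psi\in\R$ once $\mathbf b$ is extended from $[0,\delta]$ as an even $2\delta$-periodic function. This extension is continuous and satisfies $\|\mathbf b_\psi\|_0\le C$. By (S1) and (S2), the derivatives of $\Phi$ in its four $V$-arguments are $O(a)$ in $\|\cdot\|_0$. Its derivatives in $\mathbf b$ are $O(1)$.

Let a hat denote composition with the reflection $\psi\mapsto2\psi_0-\psi$, and put $W=V-\hat V$. Since $|t|e^{-\eta|t|/\sqrt\nu}\le C\sqrt\nu$, the two Lipschitz bounds in $\psi$ give
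\[
\|\mathbf b-\hat{\mathbf b}\|_*+\|\cG^{\rm sl}-\hat\cG^{\rm sl}\|_*\le C\sqrt\nu .
\]
By evenness again, $\hat\Phi$ is the same function evaluated on $\hat V$ and $\hat{\mathbf b}$. The mean value theorem thus yields
\begin{equation}\label{Gdiff}
\|\cG-\hat\cG\|_*\le Ca\,\tn W_*+C\sqrt\nu .
\end{equation}

On the other hand, $(L-\Lambda)W=\sigma(\cG-\hat\cG)$. Lemma \ref{linear} (a) bounds $\tn{(I-\Pi)W}_*$ by $C\|\cG-\hat\cG\|_*$. The remaining component $A-\hat A$ vanishes at $\psi_0$ together with its derivative, because $A'(\psi_0)=0$. So
\[
(A-\hat A)(\psi)=-\frac{\sigma}{\mu k}\int_{\psi_0}^\psi\sin\big(k(\psi-\psi')\big)\,\langle\cG_1-\hat\cG_1\rangle(\psi')\,d\psi' ,
\]
and $\tn{A-\hat A}_*\le C\|\cG-\hat\cG\|_*$ as well. Together with \eqref{Gdiff}, this gives
\[
\tn W_*\le Ca\,\tn W_*+C\sqrt\nu .
\]
The left side is finite, so $\tn W_*\le C\sqrt\nu$. The weight is bounded below for $|\psi-\psi_0|\le4/k$, and the claim follows.
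\end{proof}

\begin{cor}\label{amplitude}
Suppose in addition that $A(0)=a$. Then $A-ik^{-1}A'=\rho e^{i\varphi}$ on $[0,\delta]$, where
\[
\varphi(0)=0,\qquad |\rho-a|\le Ca^2,\qquad |\varphi'-k|\le Cak .
\]
\end{cor}

\begin{proof}
Put $\zeta=A-ik^{-1}A'$ and $\rho=|\zeta|$. Since $A$ is even, $\zeta(0)=a$. By \eqref{homotopy} and \eqref{small},
\begin{equation}\label{zeta}
\zeta'=ik\big(\zeta+O(a^2)\big).
\end{equation}
Hence $|\rho-a|\le C_1a^2$ on $[-4/k,0]$. Let $C_2$ be the constant in Proposition \ref{reflection}. Starting from $\psi_0=0$, we construct critical points $\psi_l\ge2l/k$ of $A$ such that
\begin{equation}\label{induct}
|\rho-a|\le C_1a^2+lC_2\sqrt\nu\qquad\text{on }[-4/k,\psi_l].
\end{equation}
Suppose that $\psi_l\le\delta$ has been found. Reflection about $\psi_l$ gives the bound in \eqref{induct}, with $l+1$ in place of $l$, up to $\psi_l+4/k$. Since $l\le k\delta$, assumption \eqref{order} gives $(l+1)\sqrt\nu\le C\delta\le Ca^2$. So $\rho=a+O(a^2)$ on this interval, with a constant independent of $l$. By \eqref{zeta}, the argument of $\zeta$ increases there at the rate $k(1+O(a))$. The next critical point $\psi_{l+1}$ therefore lies in $[\psi_l+2/k,\psi_l+4/k]$. We continue until $\psi_l>\delta$.
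\end{proof}

\section{Applications}\label{applications}

We now combine the preceding estimates with a degree argument to obtain the dissipation anomaly for a fixed force. We then use the same unstable mode in general domains, and compute the resulting energy flux.

\subsection{Dissipation anomaly for a fixed force}

\begin{thm}\label{main}
There are constants $a_0,c,C>0$ with the following property. Fix $0<\delta\le a_0^2$, and let $\Omega$ and $f$ be given by \eqref{force}. Let $a\in[\sqrt\delta,a_0]$. Then for every sufficiently small $\nu>0$, the problem \eqref{NS}, \eqref{SF} has a solution $\bu_\nu\in C^\infty(\overline\Omega)$ such that
\begin{enumerate}[(a)]
\item $|\bu_\nu|\le C/\delta$ and $\nu|\DD\bu_\nu|^2\le Ca^2$ everywhere in $\Omega$;
\item for every open set $O\subset\Omega$,
\[
\liminf_{\nu\to0}\ \nu\int_O|\DD\bu_\nu|^2\ \ge\ ca^2\,|O| .
\]
\end{enumerate}
In particular, \eqref{anomaly} holds.
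\end{thm}

\begin{proof}
The function $k(\tau)$ is $\nu^{-1/2}$ times a fixed increasing function. So for small $\nu$ there are an integer $j\ge1$ and a number $\tau_j\in[0.9,1.1]$ with $k(\tau_j)\delta=j\pi$. Let $\mathcal O$ be the set of pairs $(B,\tau)\in C^1([0,\delta])\times(1/2,2)$ for which
\[
B-ik(\tau)^{-1}B'=\rho e^{i\varphi},\qquad
a/2<\rho<2a,\qquad|\varphi(0)|<1,\qquad|\varphi(\delta)-j\pi|<1,
\]
with $\varphi$ continuous. This set is open and bounded, and $|B|\le2a$ on its closure. On $\overline{\mathcal O}$ we define
\[
\mathcal T_\sigma(B,\tau)=\big(A,\ \tau+a-B(0)\big),
\]
where $A$ is the amplitude of the solution in Proposition \ref{slaving}. For fixed $\nu$ these amplitudes are bounded in $W^{2,\infty}$. Hence $\mathcal T_\sigma$, $0\le\sigma\le1$, is a compact homotopy.

At a fixed point we have $A=B$ and $A(0)=a$, so Corollary \ref{amplitude} applies. It gives $\rho=a+O(a^2)$ and $\varphi(0)=0$. Since $A'(\delta)=0$, we also have $\varphi(\delta)=j\pi$. Integrating the bound on $\varphi'$ gives $k(\tau)=k(\tau_j)(1+O(a))$, and so $|\tau-\tau_j|\le Ca$. Thus no fixed point lies on $\partial\mathcal O$. The Leray-Schauder degree of $I-\mathcal T_\sigma$ on $\mathcal O$ is therefore independent of $\sigma$.

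For $\sigma=0$ we have $A=K_\tau B$, where $K_\tau=2k^2(k^2-\partial_\psi^2)^{-1}$ with Neumann conditions. The only fixed point in $\mathcal O$ is $B_j=a\cos(j\pi\psi/\delta)$, $\tau=\tau_j$. The derivative of $I-\mathcal T_0$ at that point is
\[
(\dot B,\dot\tau)\mapsto\Big((I-K_{\tau_j})\dot B-\dot\tau\,\frac{k'(\tau_j)}{k(\tau_j)}\,B_j,\ \ \dot B(0)\Big).
\]
The operator $I-K_{\tau_j}$ is symmetric in $L^2$, and its kernel is spanned by $B_j$. If the derivative vanishes at $(\dot B,\dot\tau)$, pairing with $B_j$ gives $\dot\tau=0$. Then $\dot B$ is a multiple of $B_j$ with $\dot B(0)=0$, so $\dot B=0$. The fixed point is thus nondegenerate, and the degree is $\pm1$.

Consequently $\mathcal T_1$ has a fixed point. It solves \eqref{homotopy} with $\sigma=1$, hence \eqref{system}. Proposition \ref{back} gives a smooth solution $\bu_\nu=\bu/\sqrt\tau$ of \eqref{NS}, \eqref{SF} with the force $f$ and the viscosity $\nu$.

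The bound on $|\bu_\nu|$ follows from \eqref{velocity} and \eqref{mises}. By \eqref{rules}, \eqref{small} and Corollary \ref{amplitude}, we have pointwise, in the variables $(x,n)$,
\[
\sqrt\mu\,(u_n,w_n)=-\sqrt\lambda\,a\sin\varphi\ E_1(x)+O(a^2),\qquad
\sqrt\mu\,(u_x,w_x,v_x,v_n)=O(a^2).
\]
The rigid rotation in \eqref{velocity} does not contribute to $\DD\bu$, and $|E_1|\ge c$. The formulas preceding \eqref{bc} then give
\[
ca^2\sin^2\varphi-Ca^3\ \le\ \nu|\DD\bu_\nu|^2\ \le\ Ca^2 .
\]
This completes Part (a). Along each $n$-line, $\varphi$ increases at the rate $k(1+O(a))$, and $k\to\infty$. So the average of $\sin^2\varphi$ over any fixed segment of such a line is at least $1/3$ for small $\nu$. Part (b) follows from Fatou's lemma.
\end{proof}

\begin{rem}
The domain and the force do not depend on $a$. When $\delta$ is small, the choices $a=\sqrt\delta$ and $a=a_0$ give two families of steady solutions of the same problem whose dissipation rates stay positive and stay apart as $\nu\to0$. The force therefore does not determine the limiting rate of dissipation.
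\end{rem}

\subsection{On the dissipation anomaly in general domains}

The walls were used above to end the train of oscillations. If the force may vary slightly with $\nu$, we can instead let the amplitude decay smoothly to zero.

\begin{thm}\label{anydomain}
Let $\mathcal B\subset\R^3$ be a ball. There are a field $f_0\in C_c^\infty(\mathcal B)$ and, for all small $\nu>0$, fields $\bu_\nu,p_\nu,f_\nu\in C^\infty_c(\mathcal B)$ that solve \eqref{NS} with the force $f_\nu$ and satisfy
\[
\sup_\nu\|\bu_\nu\|_{L^\infty}<\infty,\qquad
\lim_{\nu\to0}\nu\int|\nabla\bu_\nu|^2>0,\qquad
\|f_\nu-f_0\|_{C^m}=O(\nu^{1/3})\quad\text{for every }m .
\]
\end{thm}

The proof is a two-scale expansion. We use the coordinates of Section \ref{setup} on $-\delta<n<2\delta$, and we choose $\delta$ so that $1/\delta$ and $\epsilon/(2\delta)$ are integers. Since $\epsilon$ is rational, such $\delta$ can be arbitrarily small. Put $\lambda_1=\lambda(1)$, $\ell=\sqrt{\nu/\lambda_1}$, and
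\[
Z=\frac n\ell+y-\int_0^x\omega(x')\,dx',\qquad \omega=\frac{\epsilon}{2\delta}+w_1 ,
\]
where $w_1$ is the function $w_\tau$ in \eqref{base} at $\tau=1$. The phase $Z$ is well defined modulo $2\pi$. On functions of $(x,n,Z)$, the derivatives in \eqref{components} become
\[
\partial_x\to\partial_x-\omega\partial_Z,\qquad
\partial_n\to\partial_n+\ell^{-1}\partial_Z,\qquad \partial_y\to\partial_Z .
\]
Let $b(n)=\exp(-1/(n(\delta-n)))$ on $(0,\delta)$, and $b=0$ elsewhere. We take
\begin{equation}\label{ansatz}
u=1+b\alpha,\qquad v=\ell b\,(\beta-\gamma+\omega\alpha),\qquad
w=w_\tau+\varsigma+b\gamma,\qquad p=\ell b\,\pi .
\end{equation}
Now $\alpha,\beta,\gamma,\pi$ are functions of $(x,n,Z)$ with mean zero in $Z$, and $\tau,\varsigma$ are functions of $n$. The viscosity in \eqref{components} is taken to be $\nu=\lambda_1\ell^2$, and the force will be defined at the end. A superscript $\circ$ denotes the part of a function with mean zero in $Z$.

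For these fields,
\begin{gather*}
D=u\partial_x+v\partial_n+(w_\tau-w_1+\varsigma+b\beta)\partial_Z,\\
\operatorname{div}\bu=b(\alpha_x+\beta_Z)+\ell\,\partial_n\big(b(\beta-\gamma+\omega\alpha)\big).
\end{gather*}
So the unforced equations \eqref{components} are polynomial in $\ell$, with no negative powers. We take their parts of mean zero and divide by $b$. At $\ell=0$, the last equation gives $\beta=-\partial_Z^{-1}\alpha_x$. The second gives $\pi_Z=b^{-1}g_2^2Q_2^\circ$. The first and third become the \emph{cell problem} $\mathcal C=0$ for $Y=(\alpha,\gamma)$, where
\begin{gather*}
\mathcal C=\Big\{(1+b\alpha)Y_x+(w_\tau-w_1+\varsigma-b\,\partial_Z^{-1}\alpha_x)Y_Z
-\lambda_1g_2^{-2}Y_{ZZ}+(0,\alpha w_\tau')-\tilde Q\Big\}^\circ,\\
\tilde Q=b^{-1}\big[(Q_1,Q_3)(1+b\alpha,\,0,\,w_\tau+\varsigma+b\gamma)-(Q_1,Q_3)(1,\,0,\,w_\tau+\varsigma)\big].
\end{gather*}
Here $b$, $n$, $\delta$ appear only as parameters, and $\mathcal C$ is analytic in them near zero. For $\varrho>0$, let $\mathcal A_\varrho$ be the Banach algebra of real functions $\sum G_{ml}e^{i(mx+lZ)}$ with norm $\sum e^{\varrho(|m|+|l|)}|G_{ml}|$. Let $\mathcal A_\varrho^\circ$ be its subspace of mean zero in $Z$. Let $\mathcal A^2_\varrho\subset\mathcal A^\circ_\varrho$ be the space with the additional weight $|m|+l^2$.

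\begin{lem}\label{cell}
There is $\varrho_0>0$ such that, for $(b,n,\delta)$ near zero, the equation $\mathcal C=0$ has a solution $(Y_0,\tau_0,\varsigma_0)\in\mathcal A^2_{\varrho_0}\times\R^2$ with $Y_0\neq0$. The derivative of $\mathcal C$ in $(Y,\tau,\varsigma)$ at this solution has a right inverse that is bounded from $\mathcal A^\circ_\varrho$ to $\mathcal A^2_\varrho\times\R^2$ for every $0<\varrho\le\varrho_0$. The solution and the right inverse depend smoothly on $(b,n,\delta)$.
\end{lem}

The proof is given in the appendix.

\begin{proof}[Proof of Theorem \ref{anydomain}]
Fix $\delta$ so small that Lemma \ref{cell} applies with $b=b(n)$ for all $-\delta\le n\le2\delta$. This defines the leading terms $Y_0,\beta_0,\pi_0,\tau_0,\varsigma_0$ as smooth functions of $n$.

We first solve the equations of mean zero to all orders in $\ell$ on $0<n<\delta$. Call a function \emph{tempered} if, for some $\varrho>0$, each of its $n$-derivatives is bounded in $\mathcal A_\varrho$ by a constant times a power of $1/(n(\delta-n))$. Tempered functions are preserved by products, by derivatives, by $\partial_Z^{-1}$, and by the right inverse in Lemma \ref{cell}. They are also preserved by $b^{-1}\partial_nb=\partial_n+b'/b$. Every term of mean zero in the equations contains $b$ or a derivative of $b$. So the equations have tempered coefficients after division by $b$.

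Insert the formal series $(Y,\beta,\pi,\tau,\varsigma)=\sum_j\ell^j(Y_j,\beta_j,\pi_j,\tau_j,\varsigma_j)$, and suppose that the terms of index less than $j$ are known and tempered. At order $\ell^j$, the divergence equation gives $\beta_j=-\partial_Z^{-1}\partial_x\alpha_j$ plus a known tempered function. The first and third equations then prescribe the derivative of $\mathcal C$ applied to $(Y_j,\tau_j,\varsigma_j)$, and we solve them by Lemma \ref{cell}. The second equation then gives $\partial_Z\pi_j$. Thus all the terms exist and are tempered.

Next we truncate the series. Let $\chi(n)$ be a cutoff that equals $1$ on $[2L_\ell^{-1},\delta-2L_\ell^{-1}]$ and is supported in $[L_\ell^{-1},\delta-L_\ell^{-1}]$, where $L_\ell=\log^2\ell$, with $|\chi^{(m)}|\le C_mL_\ell^m$. Given $J$, we keep the terms with $j\le J$ and multiply those with $j\ge1$ by $\chi$. On the support of $\chi$, each derivative of a tempered function is bounded by a power of $L_\ell$. Where $\chi\ne1$, the function $b$ and its derivatives are $O(\ell^N)$ for every $N$. Hence the divergence and the mean-zero part of the momentum equation are $O(\ell^{J+1})$ times a power of $L_\ell$, and so is each of their derivatives in $(x,n,Z)$.

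The divergence has mean zero in $Z$, and $\partial_y=\partial_Z$. We can therefore remove it exactly by adding $-\partial_Z^{-1}\operatorname{div}\bu$ to $w$. This does not change the preceding bound. Outside $0<n<\delta$, the field $\bu$ is independent of $\ell$ and has no $n$-component. We multiply it by a fixed function of $n$ that equals $1$ on $[0,\delta]$ and is compactly supported in $(-\delta,2\delta)$. The result is a divergence-free field $\bu^J\in C^\infty_c(\R^3)$, with a pressure $p^J\in C_c^\infty(\R^3)$. Define
\[
f^J=\bu^J\cdot\nabla\bu^J+\nabla p^J-\nu\Delta\bu^J .
\]
Let $f_0$ be the $Z$-mean of the term of order $\ell^0$ in $f^J$. It involves only the leading terms, so it is smooth, compactly supported, and independent of $J$ and $\ell$. The $Z$-mean of $f^J-f_0$ is $O(\ell)$ times a power of $L_\ell$ in every $C^m$. On the part of mean zero, a physical derivative costs a factor $\ell^{-1}$. Consequently
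\[
\|f^J-f_0\|_{C^J}\le C_J\,\ell\,L_\ell^{C_J}.
\]
The same quantity bounds the difference between $\bu^J$ and its leading term in $C^1$ of the variables $(x,n,Z)$. We let $J=J(\ell)$ tend to infinity so slowly that this quantity is at most $\ell^{2/3}$. This defines $\bu_\nu$, $p_\nu$, $f_\nu$, and gives the bounds on $\bu_\nu$ and $f_\nu-f_0$.

Integration in $y$ averages over $Z$. Since $|\nabla n|=g_2^{-1}$, we obtain
\[
\lim_{\nu\to0}\nu\int|\nabla\bu_\nu|^2
=\frac{\lambda_1}{\delta}\int_0^\delta\!\!\int_{\T^2}\frac{b^2}{g_2^2}
\Big(g_1^2(\partial_Z\alpha_0)^2+g_3^2(\partial_Z\gamma_0)^2\Big)\,dx\,dZ\,dn .
\]
This is positive because $Y_0$ is nonzero and has mean zero in $Z$. Finally, a translation and a fixed dilation of space move all supports into $\mathcal B$. They multiply the viscosity and the force by constants.
\end{proof}

\begin{rem}
Using an envelope that vanishes to infinite order, and leaving an error of infinite order in the force, is also a feature of the blowup constructions \cite{openai,leiren}. The waves there are transient and small relative to the mean flow. Here they are steady and their amplitude is independent of $\nu$.
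\end{rem}

\subsection{Energy flux and the four-thirds law}

We place the solutions of Theorem \ref{anydomain} in $\T^3=(\R/2\pi\mathbb Z)^3$, and denote the average over $\T^3$ by $[\,\cdot\,]$. Then $\cE_\nu=\nu[\,|\nabla\bu_\nu|^2]$ converges to a number $\cE>0$. As in \cite{dpt}, let
\[
\mathbf v\odot_\xi\mathbf w=-\frac i2\big((e_\xi\cdot\mathbf w)\,\pi_{\xi^\perp}\mathbf v+(e_\xi\cdot\mathbf v)\,\pi_{\xi^\perp}\mathbf w\big),
\]
where $e_\xi=\xi/|\xi|$ and $\pi_{\xi^\perp}$ is the projection onto $\xi^\perp$. With a hat now denoting Fourier coefficients, the energy flux through the wavenumber $\kappa$ is
\[
\mathcal F_\nu(\kappa)=-\sum_{0<|\xi|\le\kappa}\ \sum_{\xi'\in\mathbb Z^3}|\xi|\,
\big(\hat\bu_\nu(\xi')\odot_\xi\hat\bu_\nu(\xi-\xi')\big)\cdot\overline{\hat\bu_\nu(\xi)} .
\]
Write $\delta_{\mathbf h}\bu=\bu(\cdot+\mathbf h)-\bu$, and let $S_\nu(r)$ be the average of $[\,|\delta_{re}\bu_\nu|^2\,\delta_{re}\bu_\nu\cdot e\,]$ over unit vectors $e$.

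\begin{cor}\label{flux}
For small $\nu$, all $\kappa\ge1$ and all $0<r\le1$,
\[
|\mathcal F_\nu(\kappa)-\cE_\nu|\le C\big(\kappa^{-1}+\nu\kappa^2\big),\qquad
\Big|\frac{S_\nu(r)}r+\frac43\cE_\nu\Big|\le C\Big(r+\frac{\sqrt\nu}r\Big).
\]
Thus $\mathcal F_\nu(\kappa)\to\cE>0$ in the range $1\ll\kappa\ll\nu^{-1/2}$, and $S_\nu(r)/r\to-\frac43\cE$ in the range $\nu^{1/2}\ll r\ll1$.
\end{cor}

\begin{proof}
Let $\bu^\kappa$ be the projection of $\bu_\nu$ onto $|\xi|\le\kappa$. Testing \eqref{NS} with $\bu^\kappa$ and with $\bu_\nu$ gives
\[
\mathcal F_\nu(\kappa)=[f_\nu\cdot\bu^\kappa]-\nu[\,|\nabla\bu^\kappa|^2],\qquad \cE_\nu=[f_\nu\cdot\bu_\nu].
\]
The first estimate follows, because $f_\nu$ is bounded in $H^1$ and $\bu_\nu$ is bounded in $L^2$.

For the second we use the standard argument (see \cite{frisch,bcpw}). With $\Gamma(\mathbf h)=[\bu_\nu\cdot\bu_\nu(\cdot+\mathbf h)]$, the K\'arm\'an-Howarth-Monin identity for a smooth steady solution is
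\[
\tfrac12\operatorname{div}_{\mathbf h}\big[\,|\delta_{\mathbf h}\bu_\nu|^2\delta_{\mathbf h}\bu_\nu\big]
+2\nu\Delta\Gamma+\big[\bu_\nu\cdot\big(f_\nu(\cdot+\mathbf h)+f_\nu(\cdot-\mathbf h)\big)\big]=0 .
\]
The last term equals $2\cE_\nu+O(|\mathbf h|)$, and $\nu|\nabla\Gamma|\le C\nu\|\nabla\bu_\nu\|_{L^2}\le C\sqrt\nu$. Integrating over $|\mathbf h|<r$ gives the estimate.
\end{proof}

\begin{rem}
These are existence results. We do not claim that the solutions are stable or typical. They hold a fixed amount of energy at wavenumbers of order $\nu^{-1/2}$, so their spectrum is not Kolmogorov's. For the same reason they do not give anomalous dissipation in finite time from one fixed initial datum. Finally, the force is exactly independent of $\nu$ only in Theorem \ref{main}, whose proof uses axial symmetry and the condition \eqref{SF}. We do not know whether one can take $f_\nu=f_0$ in the periodic box or with no-slip walls.
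\end{rem}

\section*{Appendix}

It remains to solve the cell problem.

\begin{proof}[Proof of Lemma \ref{cell}]
Choose $\varrho_0$ so small that $E$, $E^{-1}$ and the coefficients of $\mathcal C$ belong to $\mathcal A_{2\varrho_0}$. If $Y\in\mathcal A^2_\varrho$, then $Y_x$, $Y_Z$, $Y_{ZZ}$ and $\partial_Z^{-1}\alpha_x$ lie in $\mathcal A_\varrho$. So $\mathcal C$ is a smooth map from $\mathcal A^2_\varrho\times\R^2$ to $\mathcal A^\circ_\varrho$ that depends smoothly on the parameters. By \eqref{flat} and \eqref{base}, at $b=n=\delta=0$ it reduces to
\[
\mathcal C=(\partial_x-M-\lambda_1\partial_Z^2)Y+(w_\tau-w_1+\varsigma)Y_Z .
\]
Take $\tau=1$, $\varsigma=0$ and $Y=EV$. The operator $E^{-1}\mathcal C$ then acts on the two components of $V$ by the symbols $im+\lambda_1(l^2\mp1)$, $l\ne0$. They vanish only for the first component with $m=0$ and $l=\pm1$. Elsewhere their modulus is at least $c(|m|+l^2)$. Thus $Y_*=E_1(x)\cos Z$ is a solution. In the variable $V$, both the kernel and a complement of the range are spanned by $(\cos Z,0)$ and $(\sin Z,0)$.

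The two parameters $\tau$ and $\varsigma$ fill this complement. First, $E^{-1}\partial_\varsigma\mathcal C=(-\sin Z,0)$ at $Y_*$. Second, put $\Xi=E^{-1}\partial_\tau E$. Differentiating \eqref{Eeq} in $\tau$ gives
\[
\Xi_x=E^{-1}(\partial_\tau M)E+\Lambda\Xi-\Xi\Lambda-\partial_\tau\Lambda .
\]
The mean of the upper left entry shows that $\langle(E^{-1}(\partial_\tau M)E)_{11}\rangle=\lambda'(1)$. Since $\langle\partial_\tau w_\tau\rangle=0$, the component of $E^{-1}\partial_\tau\mathcal C$ in the complement is $(-\lambda'(1)\cos Z,0)$. It is nonzero by Lemma \ref{floquet}.

We restrict $Y$ by requiring that $E^{-1}(Y-Y_*)$ have no component in the kernel, with $E$ taken at $\tau=1$. In particular $Y\ne0$. On this affine space the derivative of $\mathcal C$ in $(Y,\tau,\varsigma)$ is an isomorphism, with an inverse bounded uniformly for $0<\varrho\le\varrho_0$. The implicit function theorem in $\mathcal A^2_{\varrho_0}\times\R^2$ gives the solution. At that solution the derivative differs from the one just computed by terms whose coefficients are small in $\mathcal A_{\varrho_0}$, hence in every $\mathcal A_\varrho$ with $\varrho\le\varrho_0$. A Neumann series gives the right inverse and its smooth dependence on the parameters.
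\end{proof}

\end{document}
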